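# Optimal Synchronization Strings and High-Noise Deletion Codes over Alphabets of Size $O(\varepsilon^{-3/2})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $\varepsilon$-synchronization strings of every length over an alphabet of size $O(\varepsilon^{-3/2})$. This matches the lower bound of Cheng, Haeupler, Li, Shahrasbi and Wu, and improves their upper bound of $O(\varepsilon^{-2})$. The same construction gives explicit, efficiently decodable codes of rate $\mathrm{poly}(\varepsilon)$ that correct a $1-\varepsilon$ fraction of worst-case deletions over $O(\varepsilon^{-3/2})$ letters. Uniformly random codes need $\Omega(\varepsilon^{-2})$ letters for this, whatever their rate.

We also settle two problems of Bukh and Zhou. The longest twins guaranteed in a long word over $q$ letters have relative length $\Theta(q^{-2/3})$. The smallest possible expected length of a longest common subsequence of two i.i.d. permutations of $[n]$ is $\Theta(n^{1/3})$, which disproves the conjectured lower bound of $\sqrt n$.

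## 1 Introduction

This paper is about communication when almost every transmitted symbol is deleted.

A deletion removes a symbol and leaves no mark in its place, so the receiver sees only a subsequence of the transmitted word. Deletions may be random, as in the binary deletion channel, or chosen by an adversary. In the second model, a code of length $n$ corrects a $1-\varepsilon$ fraction of deletions exactly when every two codewords $x,y$ satisfy $\mathrm{LCS}(x,y)<\varepsilon n$. Here $\mathrm{LCS}$ is the length of a longest common subsequence. The rate of a code $C\subseteq[q]^n$ is $\log|C|/(n\log q)$.

The two models are closely linked. Con and Shpilka [CS19] built explicit codes for random deletions with probability close to $1$ out of two worst-case components. Their inner code is chosen greedily, in the style of Gilbert and Varshamov. Their outer code, due to Haeupler and Shahrasbi [HS17], attaches to each symbol an index taken from a synchronization string.

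A word $S$ is an *$\varepsilon$-synchronization string* if for every two adjacent nonempty intervals $I,J$ of positions,
$$\mathrm{LCS}(S[I],S[J])<\frac{\varepsilon}{2}\,(|I|+|J|).$$
Equivalently, the edit distance between $S[I]$ and $S[J]$ exceeds $(1-\varepsilon)(|I|+|J|)$. These strings are a basic tool for reducing insertions and deletions to ordinary errors. The cost of the reduction is the size of their alphabet.

Both components raise the same question: how short can common subsequences be when only $q$ letters are available? Two long uniformly random words have a common subsequence of relative length $(2+o(1))/\sqrt q$ [KLM05]. Random constructions therefore need $q=\Omega(\varepsilon^{-2})$, and so does the Gilbert–Varshamov count. We show that an algebraic construction does polynomially better, and that for synchronization strings it is optimal.

### 1.1 Previous Work

For random deletions, the construction of [CS19] was followed by efficient codes that approach capacity [Rub22, PLW22]; see also [TPFV22]. We concentrate on the worst-case questions.

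**Synchronization strings.** Haeupler and Shahrasbi [HS17] showed that $O(\varepsilon^{-4})$ letters suffice. Cheng, Haeupler, Li, Shahrasbi and Wu [CHLSW19] reduced this to $O(\varepsilon^{-2})$, proved a lower bound of $\Omega(\varepsilon^{-3/2})$, and left the gap open.

**High-noise codes.** Guruswami and Wang [GW17] gave efficient codes for a $1-\varepsilon$ fraction of deletions with rate $\mathrm{poly}(\varepsilon)$ and alphabet size $\mathrm{poly}(1/\varepsilon)$. The codes of Bukh, Guruswami and Håstad [BGH17] use only $O(1/\varepsilon)$ letters, but their rate is exponentially small in a power of $1/\varepsilon$. To our knowledge, no codes of rate $\mathrm{poly}(\varepsilon)$ over $o(\varepsilon^{-2})$ letters were known, even non-constructively.

**Twins and permutations.** *Twins* in a word are two equal subsequences on disjoint sets of positions. Let $\mathrm{LT}(q,n)$ be the largest $t$ such that every word in $[q]^n$ contains twins of length $t$. This quantity was introduced by Axenovich, Person and Puzynina [APP13]. Bukh and Zhou [BZ16] showed that for large $n$ it lies between $\Omega(nq^{-2/3})$ and $O(nq^{-1/2})$.

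Among any three permutations of $[n]$, two have a common subsequence of length $n^{1/3}$ [BH08]. This is tight up to a constant for as many as $n^{1/3}$ permutations [BBH09, BZ16]. Bukh and Zhou conjectured that two independent samples from *any* distribution on permutations have expected $\mathrm{LCS}$ at least $\sqrt n$. Houdré and Xu [HX18] proved the bound $n^{1/3}$ and showed that the uniform distribution is not always the exact minimizer.

### 1.2 Our Results

Throughout this subsection $C$ is an absolute constant. Our first theorem determines the alphabet size of synchronization strings up to a constant factor.

**Theorem 1.1.** For every $\varepsilon\in(0,1)$ and every $n$ there is an $\varepsilon$-synchronization string of length $n$ over at most $C\varepsilon^{-3/2}$ letters. For fixed $\varepsilon$ it can be constructed deterministically in time polynomial in $n$. Conversely, if an $\varepsilon$-synchronization string over $q$ letters has length at least $5q$, then $q\ge(10\varepsilon)^{-3/2}$.

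The same alphabet suffices for codes.

**Theorem 1.2.** For every $\varepsilon\in(0,1/2)$ there is $q\le C\varepsilon^{-3/2}$ for which the following hold.

1. For every $n\ge q^2$ there is a code in $[q]^n$ with $2^{\lfloor n/q^2\rfloor}$ codewords that corrects a $1-\varepsilon$ fraction of deletions. Its rate is $\Omega(\varepsilon^3/\log(1/\varepsilon))$.
2. There is an infinite family of codes over $[q]$, of rate $\Omega(\varepsilon^5/\log(1/\varepsilon))$, that correct a $1-\varepsilon$ fraction of deletions. For fixed $\varepsilon$, they can be constructed, encoded and decoded in deterministic polynomial time.

The last two theorems answer the questions of Bukh and Zhou.

**Theorem 1.3.** For all $q$ and $n$, $\ \lfloor n/(5q)\rfloor\, q^{1/3}\le \mathrm{LT}(q,n)\le Cq^{-2/3}n$.

**Theorem 1.4.** For every $n$ there is a distribution on permutations of $[n]$ whose independent samples $\pi,\pi'$ satisfy $\mathbb E\,\mathrm{LCS}(\pi,\pi')\le 58\,n^{1/3}$. For every distribution this expectation is at least $n^{1/3}$.

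The lower bounds in Theorems 1.1, 1.3 and 1.4 are known, up to constants, from the works cited above. We include their short proofs. The upper bounds are our contribution. We do not prove that the exponent $3/2$ is optimal in Theorem 1.2, and our constant $C$ is very large.

### 1.3 Construction and Proof Overview

**Construction.** The letters are the $p^3$ polynomials of degree at most $2$ over $\mathbb F_p$. Each *label* $(i,v)\in\mathbb F_p^2$ defines a block, which lists the $p^2$ polynomials with $P(i)=v$ in increasing order of the slope $P'(i)$. Two blocks with different labels list their common letters in essentially opposite orders, so their $\mathrm{LCS}$ is constant.

This property survives if we sort the slopes only into *buckets* of $T$ consecutive values, where $T$ is a large constant. We are then free to reorder the $Tp$ letters in each bucket. Doing so with Theorem 1.4 produces many *versions* of each block. Any two versions have a common subsequence of relative length only $O((Tp)^{-2/3})$.

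Our word is a concatenation of blocks. Its sequence of labels is a word over $p^2$ letters, which we construct recursively. Its sequence of versions comes from [HS17]. The large alphabet of that sequence costs nothing, because versions are not letters of the output.

**Analysis.** Let $\delta(q)$ be the relative length of common subsequences that we achieve over $q$ letters. Pairs of blocks with different labels contribute $O(T/p^2)$. Pairs with equal labels occur at rate $\delta(p^2)$, and almost all of them have different versions. Hence, roughly,
$$\delta(p^3)\le O(T)\,p^{-2}+O\big((Tp)^{-2/3}\big)\,\delta(p^2).$$
If $\delta(p^2)\le\varphi p^{-4/3}$, the right side is $\big(O(T)+O(T^{-2/3})\varphi\big)p^{-2}$. For large $T$ this is a contraction in $\varphi$, so the exponent $2/3$ is maintained with no accumulating loss.

**Decoding.** For efficient decoding we use the resulting words as an inner code under a Reed–Solomon code, and list decode the outer code. This step follows [GW17, BGH17].

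**Comparison to [BZ16].** Ordering quadratic polynomials by value and then by slope is the construction of Bukh and Zhou, which builds on [BBH09]. It yields $p$ permutations of $p^3$ letters. By itself it does not beat random words, because so few permutations must repeat often. The new ingredients are the versions, which make a repeated label cheap, the buckets, which produce the contraction, and the recursion on labels.

### 1.4 Organization

Section 2 collects notation and tools. Section 3 builds the blocks and proves the upper bound of Theorem 1.4. Section 4 gives the recursive construction, and Section 5 analyzes it. Section 6 treats codes, and Section 7 proves the lower bounds.

## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$, and $\log$ is to base $2$. A permutation is regarded as a word with no repeated letter. A word is *$g$-spaced* if equal letters in it are at distance at least $g$. We use Bertrand's postulate in the form that $[x,2x]$ contains a prime for every real $x\ge1$.

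It is convenient to work with a quantity slightly larger than $\mathrm{LCS}$.

**Definition 2.1.** A *chain* in the grid $[a]\times[b]$ is a sequence of distinct cells in which both coordinates are nondecreasing. Given words $x$ and $y$, the cell $(j,k)$ is *matched* if $x_j=y_k$. We let $M(x,y)$ be the largest length of a chain of matched cells.

Common subsequences correspond to chains of matched cells that increase strictly in both coordinates, so $\mathrm{LCS}\le M$. A chain in $[a]\times[b]$ has at most $a+b-1$ cells. If $x$ and $y$ are cut into consecutive blocks, then the pairs of blocks visited by a chain again form a chain.

**Lemma 2.2.** If neither $x$ nor $y$ repeats a letter, then $M(x,y)=\mathrm{LCS}(x,y)$. If both are $g$-spaced, then $M(x,y)\le\mathrm{LCS}(x,y)+(|x|+|y|)/g$.

*Proof.* Consider a step of a chain of matched cells that keeps one coordinate fixed. The other coordinate moves between two occurrences of the same letter. This is impossible in the first case. In the second case it advances that coordinate by at least $g$, so there are at most $(|x|+|y|)/g$ such steps. Removing the later cell of each such step leaves a strictly increasing chain. ∎

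The next lemma is a form of the self-matching property from [HS17].

**Lemma 2.3.** Let $x$ have length $n$, and suppose that $\mathrm{LCS}(x[I],x[J])\le\delta(|I|+|J|)$ for all adjacent intervals $I,J$. Suppose that $a_1<\dots<a_t$ and $b_1<\dots<b_t$ satisfy $x_{a_k}=x_{b_k}$ and $a_k\ne b_k$ for all $k$. Then $t\le4\delta n$.

*Proof.* By symmetry it suffices to bound the number of pairs with $a_k<b_k$ by $2\delta n$. Split these pairs into groups. Group $g$ starts at the first unused pair $(\alpha_g,\beta_g)$ and takes all unused pairs whose first coordinate is less than $\beta_g$. Let $\beta_g^*$ be its largest second coordinate.

The group is a common subsequence of the adjacent intervals $[\alpha_g,\beta_g)$ and $[\beta_g,\beta_g^*]$. Its size is therefore at most $\delta$ times the length of $[\alpha_g,\beta_g^*]$. Since $\beta_g^*<\beta_{g+1}\le\alpha_{g+2}$, every position lies in at most two of these intervals. ∎

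We construct synchronization strings and codes together.

**Definition 2.4.** A list of $L$ words of length $n$ is a *$\delta$-family* if:

- **(F1)** $M(x[I],x[J])\le\delta(|I|+|J|)$ for every word $x$ in the list and all adjacent intervals $I,J$;
- **(F2)** $M(x,y)\le\delta n$ whenever $x$ and $y$ are two different entries of the list.

When $\delta\ge2$, every list is a $\delta$-family, even a list of identical constant words.

### 2.1 Facts from Probability

**Lemma 2.5.** Two independent uniform permutations of $r$ letters have expected $\mathrm{LCS}$ at most $5\sqrt r$.

*Proof.* The probability that $\mathrm{LCS}\ge k$ is at most $\binom rk/k!\le(e^2r/k^2)^k$. For $k>4\sqrt r$ this is at most $2^{-k}$. Summing over $k$ gives at most $4\sqrt r+1$. ∎

**Lemma 2.6.** Fix a distribution on a finite set $\Omega$ and a function $\kappa:\Omega^2\to[0,1]$, both with rational values. Suppose that independent samples satisfy $\mathbb E\,\kappa(\omega,\omega')\le a$. If $ma\ge2\ln L$, then there are sequences $\omega_1,\dots,\omega_L\in\Omega^m$ with
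$$\sum_{k=1}^m\kappa(\omega_{j,k},\omega_{j',k})\le3ma\qquad\text{for all }j\ne j'.$$
They can be found deterministically in time polynomial in $L$ and $m$.

*Proof.* Sample all entries independently, and let
$$Z=\sum_{j\ne j'}\ \prod_{k=1}^m\big(1+\kappa(\omega_{j,k},\omega_{j',k})\big).$$
Then $\mathbb EZ\le L^2e^{ma}\le e^{2ma}\le2^{3ma}$. Take an outcome with $Z\le\mathbb EZ$. Since $1+u\ge2^u$ on $[0,1]$, this outcome has the required property.

Conditioned on any set of entries, the expectation of $Z$ is a sum of at most $L^2$ explicit products. The method of conditional expectations therefore finds such an outcome. ∎

### 2.2 The Strings of Haeupler and Shahrasbi

We need synchronization strings over some alphabet of polynomial size. The exponent does not matter.

**Theorem 2.7** ([HS17, HS18, CHLSW19]). For every $\eta\in(0,1/2]$ and every $n$ there is an $\eta$-synchronization string of length $n$ over $\eta^{-O(1)}$ letters. For fixed $\eta$ it can be constructed deterministically in time polynomial in $n$.

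The indexing method of [HS17] turns such a string into a family.

**Lemma 2.8.** There is an absolute integer $c$ with the following property. If $\eta\in(0,1/2]$ and $n\ge6\eta^{-1}\ln L$, then there is a $5\eta$-family of $L$ words of length $n$ over at most $\eta^{-c}$ letters. For fixed $\eta$ it can be constructed in time polynomial in $L$ and $n$.

*Proof.* Let $S$ be given by Theorem 2.7. Two equal letters of $S$ at distance $d$ force $1<\eta(d+1)/2$. Hence $S$ is $(1/\eta)$-spaced.

Apply Lemma 2.6 to the uniform distribution on $\lceil3/\eta\rceil$ letters, with $\kappa$ the indicator of equality and $a=\eta/3$. This gives $L$ words $h$ of length $n$, any two of which agree in at most $\eta n$ positions. Replace each $h$ by the word $z$ with $z_k=(S_k,h_k)$.

Lemma 2.2 gives (F1) with constant $\eta/2+\eta$. For (F2), consider a common subsequence of two different words $z,z'$. It uses at most $\eta n$ cells of the form $(k,k)$. By Lemma 2.3 applied to $S$, it uses at most $2\eta n$ other cells. Lemma 2.2 now gives $M(z,z')\le3\eta n+2\eta n$. ∎

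## 3 The Inner Code

Let $p$ be prime and let $\Sigma_p$ be the set of polynomials over $\mathbb F_p$ of degree at most $2$. For $P\in\Sigma_p$ and $i\in\mathbb F_p$, let $\sigma_i(P)\in\{0,\dots,p-1\}$ be the integer representing $P'(i)$. For each $i$, the polynomial $P$ is determined by $P(i)$, $\sigma_i(P)$ and its coefficient of $X^2$.

**Definition 3.1.** Let $T\ge1$ be an integer. A *$T$-block with label $(i,v)\in\mathbb F_p^2$* is a permutation of the $p^2$ letters with $P(i)=v$, along which $\lfloor\sigma_i(P)/T\rfloor$ is nondecreasing. The letters with a given value of $\lfloor\sigma_i(P)/T\rfloor$ form a *bucket*.

There are $\lceil p/T\rceil$ buckets, each with at most $Tp$ letters. The order inside a bucket is unrestricted. The following proposition is the argument of [BZ16], extended to buckets.

**Proposition 3.2.** Two $T$-blocks with different labels have $\mathrm{LCS}$ at most $2T$.

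*Proof.* Let the labels be $(i,v)$ and $(j,v')$. If $i=j$, the blocks have no common letter. Suppose that $i\ne j$.

The common letters have the form $P_0+\gamma(X-i)(X-j)$ with $\gamma\in\mathbb F_p$. Their derivatives at $i$ and $j$ are
$$P_0'(i)+\gamma(i-j)\qquad\text{and}\qquad P_0'(j)-\gamma(i-j).$$
So distinct common letters have distinct values of $\sigma_i$, and $\sigma_i+\sigma_j$ is constant modulo $p$. As an integer, this sum takes at most two values.

Suppose that $P$ precedes $R$ in both blocks and that they have the same integer sum. The first block gives $\sigma_i(R)>\sigma_i(P)-T$. The second gives $\sigma_j(R)>\sigma_j(P)-T$, which is equivalent to $\sigma_i(R)<\sigma_i(P)+T$. Thus, among the letters of a common subsequence with a given sum, the values of $\sigma_i$ are distinct and any two differ by less than $T$. There are at most $T$ such letters for each of the two sums. ∎

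The proposition places no condition on the order of the blocks or on the order inside buckets. Randomizing both disproves the conjecture of Bukh and Zhou.

*Proof of the upper bound in Theorem 1.4.* Choose a prime $r\in[n^{1/3},2n^{1/3}]$. Sample a uniform $i\in\mathbb F_r$ and two uniform permutations $\tau,\rho$ of $\mathbb F_r$, all independently. Sort $\Sigma_r$ lexicographically by three keys:

1. the position of $P(i)$ in $\tau$;
2. the integer $\sigma_i(P)$;
3. the position in $\rho$ of the coefficient of $X^2$.

The result is a concatenation of $r$ blocks with $T=1$. Let $\pi,\pi'$ be two independent samples, with parameters $(i,\tau,\rho)$ and $(i',\tau',\rho')$.

If $i\ne i'$, a common subsequence visits at most $2r-1$ pairs of blocks. By Proposition 3.2, $\mathrm{LCS}(\pi,\pi')\le4r$.

If $i=i'$, a common subsequence uses at most $\mathrm{LCS}(\tau,\tau')$ values of $P(i)$. For each of them it uses at most $r$ slopes. For each value and slope it uses at most $\mathrm{LCS}(\rho,\rho')$ letters.

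The second case has probability $1/r$. By independence and Lemma 2.5,
$$\mathbb E\,\mathrm{LCS}(\pi,\pi')\le4r+\frac1r\cdot5\sqrt r\cdot r\cdot5\sqrt r=29r\le58\,n^{1/3}.$$
Restricting to a fixed set of $n$ letters cannot increase $\mathrm{LCS}$. ∎

We now use this distribution inside the buckets. A block has many buckets, so the bound on the expectation becomes a bound for every pair of versions. From now on $T=10^9$, and $c$ is the constant of Lemma 2.8.

**Proposition 3.3.** There is an absolute constant $p_0\ge T$ with the following property. Let $p\ge p_0$ be prime and let $N=(5p^2)^c$. Then there are $T$-blocks $B(\lambda,j)$ with label $\lambda$, for all $\lambda\in\mathbb F_p^2$ and $j\in[N]$, such that
$$\mathrm{LCS}\big(B(\lambda,j),B(\lambda',j')\big)\le\begin{cases}2T&\text{if }\lambda\ne\lambda',\\ p^{4/3}/100&\text{if }\lambda=\lambda'\text{ and }j\ne j'.\end{cases}$$

*Proof.* Let $b=Tp$ and $m=\lceil p/T\rceil$, so that $p/T\le m\le2p/T$. We apply Lemma 2.6 to the distribution of Theorem 1.4 on permutations of $[b]$, with $\kappa=\mathrm{LCS}/b$ and $a=58\,b^{-2/3}$. For a suitable $p_0$ and all $p\ge p_0$,
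$$ma\ge58\,T^{-5/3}p^{1/3}\ge2\ln N.$$
We obtain permutations $\omega_{j,k}$ of $[b]$, for $j\in[N]$ and $k\in[m]$. For $j\ne j'$ they satisfy
$$\sum_{k=1}^m\mathrm{LCS}(\omega_{j,k},\omega_{j',k})\le174\,m\,b^{1/3}\le348\,T^{-2/3}p^{4/3}\le p^{4/3}/100.$$

For each label $\lambda$, fix an injection of each of its buckets into $[b]$. Define $B(\lambda,j)$ by ordering the $k$-th bucket according to $\omega_{j,k}$.

Two blocks with the same label have the same buckets in the same order, and different buckets have disjoint letters. Their $\mathrm{LCS}$ is therefore at most the sum above. The bound for different labels is Proposition 3.2. ∎

We call $j$ the *version* of the block $B(\lambda,j)$.

## 4 Construction

All our remaining upper bounds follow from one proposition.

**Proposition 4.1.** There is an absolute constant $\varphi$ with the following property. For all $q\ge1$, $L\ge2$ and $n\ge q^2\log L$, there is a $\varphi q^{-2/3}$-family of $L$ words of length $n$ over at most $q$ letters. For fixed $q$ it can be constructed deterministically in time polynomial in $L$ and $n$.

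The construction is by induction on $q$.

**The parameters.** The constants $T$, $c$ and $p_0$ have already been fixed. Set
$$q_0=16p_0^3,\qquad\varphi=\max\{200T,\ 2q_0^{2/3}\}.$$
If $q\le q_0$, then $\varphi q^{-2/3}\ge2$, and we take $L$ constant words.

Suppose that $q>q_0$. Choose a prime $p$ with $2p^3\le q\le16p^3$, and note that $p\ge p_0$. Put $n'=\lceil n/p^2\rceil$. Since $n\ge q^2\log L\ge4p^6\log L$, we have
$$4p^4\log L\le n'\le2n/p^2.\tag{1}$$

**Encoding.** We use two auxiliary families, each consisting of $L$ words of length $n'$.

1. The *label words* $u^{(1)},\dots,u^{(L)}$ form a $\varphi p^{-4/3}$-family over the alphabet $\mathbb F_p^2$. They exist by the induction hypothesis, because $p^2<q$ and $n'\ge(p^2)^2\log L$ by (1).
2. The *version words* $z^{(1)},\dots,z^{(L)}$ form a $p^{-2}$-family over the alphabet $[N]$. They exist by Lemma 2.8 with $\eta=1/(5p^2)$, because $n'\ge30p^2\ln L$ by (1).

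For $s\in[L]$, concatenate the blocks
$$B\big(u^{(s)}_1,z^{(s)}_1\big),\ B\big(u^{(s)}_2,z^{(s)}_2\big),\ \dots,\ B\big(u^{(s)}_{n'},z^{(s)}_{n'}\big).$$
Tag every letter of the $k$-th block with the parity of $k$. The word $x^{(s)}$ consists of the first $n$ letters of the result.

**Alphabet and length.** The alphabet is $\Sigma_p\times\{0,1\}$, which has size $2p^3\le q$. The concatenation has length $n'p^2\ge n$, so $x^{(s)}$ is well defined.

**Run time analysis.** For fixed $q$, the recursion has bounded depth and the blocks of Proposition 3.3 form a table of bounded size. The version words take time polynomial in $L$ and $n$ at each level, and so does writing the output.

## 5 Correctness and Analysis

We show that $x^{(1)},\dots,x^{(L)}$ satisfy (F1) and (F2). Both proofs use the same accounting.

**Claim 5.1.** Consider a chain of matched cells between two of the constructed words, which may be equal. Suppose that it visits $e$ pairs of blocks, of which $e_{\rm lab}$ have equal labels and $e_{\rm ver}$ have equal versions. Then its length is at most
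$$2T\,e+\frac{p^{4/3}}{100}\,e_{\rm lab}+p^2e_{\rm ver}.$$

*Proof.* Blocks have no repeated letters, and the parity tags can only remove matches. By Lemma 2.2, the number of cells of the chain within one pair of blocks is at most the $\mathrm{LCS}$ of the untagged blocks.

By Proposition 3.3, this is at most $2T$ if the labels differ. It is at most $p^{4/3}/100$ if the labels agree and the versions differ. In the remaining case the versions agree, and it is at most the block length $p^2$. ∎

### 5.1 Two Different Words

**Claim 5.2.** For $s\ne s'$ we have $M(x^{(s)},x^{(s')})\le(8T+2+\varphi/50)\,n/p^2$.

*Proof.* The pairs of blocks visited by a chain form a chain in $[n']\times[n']$, so $e\le2n'$. Those with equal labels form a chain of matched cells for $u^{(s)}$ and $u^{(s')}$. By (F2) for the label words, $e_{\rm lab}\le\varphi p^{-4/3}n'$. In the same way, $e_{\rm ver}\le p^{-2}n'$.

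Claim 5.1 bounds the length of the chain by $(4T+\varphi/100+1)\,n'$. Now apply (1). ∎

### 5.2 Two Adjacent Intervals

**Claim 5.3.** Let $x=x^{(s)}$, and let $I,J$ be adjacent intervals of total length $\ell$. Then
$$M(x[I],x[J])\le3\,(2T+2+\varphi/50)\,\ell/p^2.$$

*Proof.* Assume that $I$ precedes $J$. Two occurrences of the same letter of $x$ lie in different blocks of equal parity, so a whole block lies between them. If $\ell\le p^2$, there is therefore no matched cell, and we are done.

Suppose that $\ell>p^2$. The number $h$ of blocks meeting $I\cup J$ satisfies $h\le\ell/p^2+2\le3\ell/p^2$. Let $U$ and $V$ be the intervals of indices of the blocks meeting $I$ and $J$ respectively, and let $t=\min V$. Then $\max U\in\{t-1,t\}$.

The pairs of blocks visited by a chain of matched cells form a chain in $U\times V$. Hence $e\le|U|+|V|-1\le h$.

The pair $(t,t)$ is not visited, since $I$ and $J$ are disjoint and a block has no repeated letter. Every visited pair thus lies in one of the two rectangles
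$$(U\setminus\{t\})\times V\qquad\text{and}\qquad\{t\}\times(V\setminus\{t\}).$$
Each rectangle, if nonempty, is the product of two adjacent intervals of total length at most $h$. Applying (F1) for $u^{(s)}$ and $z^{(s)}$ to both rectangles gives
$$e_{\rm lab}\le2\varphi p^{-4/3}h,\qquad e_{\rm ver}\le2p^{-2}h.$$
By Claim 5.1, the chain has length at most $(2T+\varphi/50+2)\,h$. ∎

*Proof of Proposition 4.1.* By Claims 5.2 and 5.3, the words form a $\delta$-family with $\delta=3(4T+2+\varphi/50)\,p^{-2}$. Since $q\le16p^3$, we have $p^{-2}\le7q^{-2/3}$. Therefore
$$\delta\le(84T+42+0.42\,\varphi)\,q^{-2/3}\le\varphi q^{-2/3},$$
where the last inequality uses $\varphi\ge200T$. This completes the induction. ∎

### 5.3 Proof of the Upper Bounds in Theorems 1.1 and 1.3

Apply Proposition 4.1 with $L=2$ and length $\max\{n,q^2\}$. Let $S$ consist of the first $n$ letters of one of the two words. By (F1),
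$$\mathrm{LCS}(S[I],S[J])\le\varphi q^{-2/3}(|I|+|J|)$$
for all adjacent intervals $I,J$.

For Theorem 1.1, take $q=\lceil(3\varphi/\varepsilon)^{3/2}\rceil$. Then $\varphi q^{-2/3}<\varepsilon/2$, so $S$ is an $\varepsilon$-synchronization string.

For Theorem 1.3, let $q$ be arbitrary. Twins of length $t$ in $S$ satisfy the hypothesis of Lemma 2.3, so $t\le4\varphi q^{-2/3}n$. ∎

## 6 High-Noise Deletion Codes

In this section we prove Theorem 1.2. Set $\delta=\varepsilon/8$ and $q=\lceil(\varphi/\delta)^{3/2}\rceil$, so that Proposition 4.1 provides $\delta$-families over $[q]$.

For part 1, take a family of $L=2^{\lfloor n/q^2\rfloor}$ words. By (F2), any two of them have $\mathrm{LCS}$ at most $\delta n<\varepsilon n$. In particular they are distinct.

For part 2 we use list decoding of Reed–Solomon codes.

**Theorem 6.1** ([GS99]). Given $D$ distinct points of $\mathbb F_Q^2$ and $d\ge1$, one can list all polynomials of degree at most $d$ whose graphs contain more than $\sqrt{dD}$ of the points, in deterministic time polynomial in $D$ and $Q$.

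**Encoding.** Let $Q\ge\delta^{-2}$ be a power of $2$. Set $d=\lfloor\delta^2Q\rfloor$ and $\ell=2q^2\log Q$. Proposition 4.1 gives a $\delta$-family of $Q^2$ words of length $\ell$, which we index as $w_{\alpha,\beta}$ with $\alpha,\beta\in\mathbb F_Q$.

A message is a polynomial $f$ over $\mathbb F_Q$ of degree at most $d$. Its codeword is the concatenation of the words $w_{\alpha,f(\alpha)}$, with $\alpha$ running through $\mathbb F_Q$ in a fixed order.

**Block length and rate.** The block length is $Q\ell$, and the rate is
$$\frac{(d+1)\log Q}{Q\ell\log q}\ge\frac{\delta^2}{2q^2\log q}=\Omega\Big(\frac{\varepsilon^5}{\log(1/\varepsilon)}\Big).$$

**Distance.** A common subsequence of the codewords of $f\ne f'$ visits fewer than $2Q$ pairs of inner words. At most $d$ of these pairs consist of equal words, because $f$ and $f'$ agree in at most $d$ points. Its length is therefore at most
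$$2Q\,\delta\ell+d\ell\le3\delta Q\ell<\varepsilon Q\ell.\tag{2}$$

**Decoding.** Let $y$ be a subsequence of a codeword, with $|y|\ge\varepsilon Q\ell$. Put $t=\lfloor\delta\ell\rfloor+1$. Since $\delta\ell\ge1$, we have $t\le2\delta\ell$, and so $|y|\ge4Qt$. The decoder proceeds as follows.

1. Cut the first $4Qt$ letters of $y$ into $4Q$ consecutive pieces of length $t$.
2. For each piece that is a subsequence of some $w_{\alpha,\beta}$, record the point $(\alpha,\beta)$. This point is unique by (F2).
3. Apply Theorem 6.1 to the set of recorded points.
4. Output the listed polynomial whose codeword contains $y$ as a subsequence.

**Correctness.** Fix an embedding of $y$ into the codeword of the transmitted message $f$. Fewer than $Q$ pieces cross a boundary between inner words, so at least $3Q$ pieces lie inside a single inner word. An inner word contains at most $\ell/t<1/\delta$ pieces. Hence at least $3\delta Q$ distinct recorded points lie on the graph of $f$.

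The number of recorded points is $D\le4Q$, and $\sqrt{dD}\le2\delta Q$. So $f$ is listed in step 3. By (2), it is the only polynomial that passes step 4.

For fixed $\varepsilon$, the construction of the inner family, the encoding and all four decoding steps take time polynomial in $Q$. This proves Theorem 1.2. ∎

## 7 Matching Lower Bounds

For completeness we prove the known lower bounds, following [BH08, BZ16, HX18, CHLSW19].

**Lemma 7.1** ([BH08]). Any three permutations $\pi_1,\pi_2,\pi_3$ of the same $t$ letters satisfy
$$\mathrm{LCS}(\pi_1,\pi_2)\cdot\mathrm{LCS}(\pi_1,\pi_3)\cdot\mathrm{LCS}(\pi_2,\pi_3)\ge t.$$

*Proof.* For a letter $a$ and $j<k$, let $h_{jk}(a)$ be the largest length of a common subsequence of $\pi_j$ and $\pi_k$ that ends in $a$. Any two letters appear in the same order in two of the three permutations, and then the corresponding $h_{jk}$ takes different values on them. So the map $a\mapsto(h_{12}(a),h_{13}(a),h_{23}(a))$ is injective. ∎

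Apply the lemma to three independent samples from a distribution on permutations of $[n]$. By the inequality of arithmetic and geometric means, the average of the three $\mathrm{LCS}$ values is at least $n^{1/3}$. Taking expectations completes the proof of Theorem 1.4.

Next consider a word of length $5q$ over $q$ letters. Group the occurrences of each letter into disjoint triples. At most $2q$ positions are left over, so there are at least $q$ triples. Order the triples in three ways: by their first, their second and their third positions.

By Lemma 7.1, two of these orders have a common subsequence of length at least $q^{1/3}$. The corresponding positions form twins of that length. Applying this to $\lfloor n/(5q)\rfloor$ disjoint intervals of a word of length $n$, and concatenating the twins, completes the proof of Theorem 1.3.

Finally, suppose that the word of length $5q$ is a substring of an $\varepsilon$-synchronization string. Lemma 2.3 with $\delta=\varepsilon/2$ gives $q^{1/3}\le10\varepsilon q$. This completes the proof of Theorem 1.1. ∎

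## 8 Open Questions

The main remaining question is whether the exponent $3/2$ is also optimal for codes of rate $\mathrm{poly}(\varepsilon)$. The argument of Section 7 does not apply to codes, since different codewords may use different letters in corresponding intervals. Some assumption on the rate is necessary, because the codes of [BGH17] have positive rate over $O(1/\varepsilon)$ letters.

Random codes attain the optimal order of rate, $\Theta(\varepsilon)$, over $O(\varepsilon^{-2})$ letters. It would be interesting to find the best rate for alphabets of size $\varepsilon^{-a}$ with $3/2\le a<2$.

Our constants are far too large to say anything about small alphabets. In particular, the results here do not improve the known rates for the binary deletion channel. We do not know whether a similar algebraic construction can improve on the greedy binary inner code of [CS19].
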